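\documentclass[letterpaper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,framed}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{observation}[lemma]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\MPC}{\ensuremath{\mathsf{MPC}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\Light}{Light}
\DeclareMathOperator{\Live}{Live}
\DeclareMathOperator{\Mem}{Mem}
\newcommand{\Bad}{\mathrm{Bad}}

\title{Massively Parallel Graph Connectivity Below $\log\log n$ Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study connected components in the \emph{Massively Parallel Computations} (\MPC{}) model, with $n^\delta$ space per machine and linear total space. Since the work of Behnezhad, Dhulipala, Esfandiari, \L\k{a}cki and Mirrokni [FOCS 2019], the best bound for graphs of diameter $D$ has been $O(\log D+\log\log n)$ rounds. The additive term has been removed for forests, but not reduced for general graphs.

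We give an algorithm for general graphs that takes
\[
O\Big(\log D\cdot\Big\lceil\frac{\log\log\log n}{\log\log D}\Big\rceil\Big)
\]
rounds. This is $O(\log D+(\log\log n)^{\epsilon})$ for every constant $\epsilon>0$. Thus $O(\log D)$ rounds suffice whenever $D\ge 2^{(\log\log n)^\epsilon}$, where previously $D\ge\log^\epsilon n$ was needed. For all smaller diameters the bound is $O(\log D\cdot\log\log\log n)$. The algorithm is randomized, is correct with high probability, and need not be given $D$.
\end{abstract}

\section{Introduction}
If every connected component of a graph has diameter at most $D$, then squaring the graph $\lceil\log D\rceil$ times reveals the components. This takes $O(\log D)$ parallel rounds, but it can turn a sparse graph into one with quadratically many edges. For massive inputs the total space has to stay proportional to the input size, which raises the following question.
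\begin{center}
\emph{How close to $O(\log D)$ rounds can we get with linear total space?}
\end{center}

\paragraph{The \MPC{} model.}
In this model~\cite{KSV,GSZ}, a graph with $n$ vertices and $m$ edges is spread over machines that hold $O(n^\delta)$ words each, for an arbitrary constant $\delta\in(0,1)$. In one round, each machine computes locally and then sends and receives $O(n^\delta)$ words. We assume that the graph is simple and has no isolated vertices, and we allow $O(m)$ words of space in total.

\paragraph{What we know.}
Write
\[
K:=2+\log\log_{1+m/n}n,
\]
so that $K=O(\log\log n)$ always and $K=\Theta(\log\log n)$ for sparse graphs. Andoni, Song, Stein, Wang and Zhong~\cite{ASSWZ} gave an algorithm with $O(K\log D)$ rounds. Behnezhad, Dhulipala, Esfandiari, \L\k{a}cki and Mirrokni~\cite{BDELM} improved this to $O(\log D+K)$. Coy and Czumaj~\cite{CC} achieved the same bound deterministically; see also~\cite{FGG}. Balliu, Latypov, Maus, Olivetti and Uitto~\cite{BLMOU} highlighted the question of whether the dependence on $n$ is necessary, and obtained $O(\log D)$ rounds for forests.

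Under the 1-vs-2-cycles conjecture, $\Omega(\log D)$ rounds are necessary when $D\ge\log^{1+\Omega(1)}n$~\cite{BDELM}. This extends to smaller $D$ for algorithms that must find the components of diameter at most $D$ even in the presence of other components~\cite{CC}.

\paragraph{Our contribution.}
We show that the additive $\log\log n$ is not inherent for general graphs.

\begin{framed}
\begin{theorem}[main result]\label{thm:main}
There is a strongly sublinear \MPC{} algorithm with $O(m)$ total space and the following guarantee. If all components of the input have diameter at most $D$, where $D\ge4$, then with high probability it finds them in
\[
O\Big(\log D\cdot\Big\lceil\frac{\log K}{\log\log D}\Big\rceil\Big)
\]
rounds. The algorithm is not given $D$.
\end{theorem}
\end{framed}

\paragraph{Comparison with the state-of-the-art.}
The bound of Theorem~\ref{thm:main} is always $O(\log D+K)$, and it is $o(K)$ whenever $\log D=o(K)$. So it improves on the bound of~\cite{BDELM,CC,FGG} throughout the range in which their additive term dominates. In particular, for every constant $\epsilon>0$:
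\begin{itemize}
\item It is $O(\log D)$ for $D\ge2^{(\log\log n)^\epsilon}$, and it is $O(\log D+(\log\log n)^\epsilon)$ for all $D$.
\item It is $O(\log D\cdot\log\log\log n)$ for all $D$. For sparse graphs of diameter $(\log\log n)^2$, say, this gives $O((\log\log\log n)^2)$ rounds in place of $O(\log\log n)$.
\end{itemize}
We do not obtain $O(\log D)$ rounds for every $D$. A factor of $O(\log\log\log n)$ remains for the smallest diameters, and removing it is open. Also, our algorithm is randomized, unlike~\cite{CC,FGG}, and its running time depends on the largest diameter of a component, unlike~\cite{BDELM}.

\subsection{Further Related Work}
Liu, Tarjan and Zhong~\cite{LTZ} obtained $O(\log D+K)$ time on a PRAM. Bounds in terms of the spectral gap, again with an additive $\log\log n$, appear in~\cite{ASW,FLS}.

We build on several known ideas. Our outer loop is a variant of the level-based algorithm of~\cite{BDELM}, and our basic step is the truncated exponentiation and leader contraction of~\cite{ASSWZ}. Solving a random edge sample in order to filter the other edges is familiar from Karger, Klein and Tarjan~\cite{KKT}. Looking up the pivot of one vertex in the list of another comes from the distance oracles of Thorup and Zwick~\cite{TZ}. Section~\ref{sec:small} combines random-shift clustering~\cite{LS,MPX} with the idea of scaling edge lengths by layer so that shortest paths have few hops~\cite{FL,ASZ}.

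\subsection{Paper Organization}
Section~\ref{sec:overview} is an informal overview. Section~\ref{sec:main} presents the outer loop. Section~\ref{sec:oracles} introduces our main tool, ancestor oracles, and Section~\ref{sec:fast} uses them to speed up the loop on graphs with few edges. Section~\ref{sec:final} proves Theorem~\ref{thm:main}. Appendix~\ref{apx} covers the routine \MPC{} implementation.

\section{High-Level Overview of Techniques}\label{sec:overview}

\paragraph{Shortcut or promote.}
One can view the algorithm of~\cite{BDELM} as follows. Suppose there are $\beta$ words of space per vertex. In $O(1)$ rounds, each short walk is either replaced by a shorter one, or is \emph{promoted} to a smaller graph that has $\beta^{1+\Omega(1)}$ words per vertex. A path can be halved $\log D$ times and promoted $K$ times, which gives $O(\log D+K)$ rounds. We make promotions much stronger. After preprocessing, one promotion will take us from $\beta$ to $\beta^{2^W}$ words per vertex, for a large $W$.

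\subsection{Our Connectivity Algorithm: The Roadmap}
Each component has a spanning tree of depth at most $D$. We never compute this tree, but its existence gives two useful properties.

\medskip\noindent\textbf{Property 1} (see Lemma~\ref{lem:core})\textbf{.}
Any weighted set of vertices in a component splits into a few parts, each with a common ancestor that we call its \emph{core}. Even in a sparse random sample of the edges, a noticeable share of the set stays connected to that core.

\medskip
Suppose we have already solved the sample, in the sense that each vertex has a short list that names the ancestors it stays connected to. We call these lists an \emph{oracle}. A set can then learn the names of its cores by consulting a few random members.

\medskip\noindent\textbf{Property 2} (see Lemma~\ref{lem:pivot})\textbf{.}
Given an oracle and any family of sets, each inside a component, we can choose in $O(1)$ rounds one \emph{pivot} per vertex and a short list per set, so that almost every member of a set finds its pivot in the list of that set.

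\medskip
Apply this to the neighborhoods of a graph. The two ends of almost every walk of length two now share a list entry, through which they can be joined. Repeating a few times handles almost all walks of constant length. The exceptions are so rare that we can afford to explore their neighborhoods in full.

\paragraph{The recursion.}
It is enough to solve the sample partially, up to the point where there are $\beta^{2^W}$ words per vertex. Walks that run into the unsolved part are promoted to that point. In $O(\log D)$ rounds we can perform $\log D$ such promotions, and so we obtain partial solutions with $W\log D$ in place of $W$. These yield stronger oracles, and so on. An oracle does not depend on the sets it is later applied to. Hence all oracles at one depth of the recursion are built in parallel, and the depth is about $\log K/\log\log D$.

The main difficulty is to turn a partial solution into \emph{short} lists. We show that a vertex whose list would be too long belongs to a large set, whose core lies strictly higher in the tree. This can happen at most $D$ times in a row, and we follow all these steps in $O(\log D)$ rounds (Lemma~\ref{lem:chain}).

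\section{Main Algorithm: Flattening a Graph}\label{sec:main}

Let $N=m+n$, which we assume is large. Logarithms are binary. ``With high probability'' (w.h.p.) means with probability $1-N^{-c}$ for any desired constant $c$; we only take union bounds over polynomially many events. Until the end of Section~\ref{sec:final}, we assume that $D$ is known and that $4\le D\le\log N$. We write $|H|$ for the number of vertices plus edges of a graph $H$.

Every edge that we add, and every map or list that we compute, relates only vertices of the same component of the input. This will be evident from the constructions, and it holds regardless of the random choices.

\subsection{The Algorithm}

\begin{definition}
A \emph{$\Delta$-flattening} of a graph $F$ consists of a graph $\widehat F$, a map $\varphi$ from $V(F)$ onto $V(\widehat F)$, and a set $R\subseteq V(\widehat F)$ with $|R|\le N/\Delta$. We require that whenever $\dist_F(x,y)\le 2D$, the vertex $\varphi(x)$ is within distance $7$ in $\widehat F$ of $\varphi(y)$ or of $R$.
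\end{definition}

Note that $R=\emptyset$ if $\Delta>N$. When $F$ has at most $N/\beta$ vertices, we measure the difficulty of flattening it by
\[
\gap(\beta,\Delta):=\max\{1,\ \log(\log\Delta/\log\beta)\}.
\]

Let $H$ be a graph on a vertex set $U$. A walk is \emph{short} if it has at most $15$ edges. A set of new edges on $U$ \emph{shortcuts} a walk if its ends are joined by a path of at most $4$ new edges. A \emph{$\beta$-clustering} is a partial map on $U$ that takes at most $N/\beta$ values. Its fibers are called \emph{clusters}.

\begin{definition}
A \emph{$(\beta\to\beta')$-reduction} takes $H$ and a $\beta$-clustering $f$. In $O(1)$ rounds it outputs new edges on $U$ and, w.h.p., a $\beta'$-clustering $f'$ such that every short walk of $H$ inside $\dom f$ is shortcut or lies inside $\dom f'$.
\end{definition}

Reductions on the same graph $H$ can be composed. The following loop takes thresholds $\beta_0<\dots<\beta_h$, a number of iterations $\tau$, and a graph $F_0=F$ with at most $N/\beta_0$ vertices.

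\begin{framed}
\noindent\textbf{Algorithm 1.} Give every vertex level $0$. For $i=0,\dots,\tau-1$:
\begin{enumerate}
\item For all $j<h$ in parallel, apply a $(\beta_j\to\tau\beta_{j+1})$-reduction to the subgraph of $F_i$ induced by level $j$, with $f$ the identity. Add the new edges.
\item In each cluster returned for level $j$, choose one vertex, join it to the rest of the cluster, and raise its level to $j+1$.
\item Let $\varphi_i(v)$ be a vertex of maximum level within distance $15$ of $v$ in the resulting graph. Let $F_{i+1}$ be the image of this graph under $\varphi_i$, without loops or parallel edges.
\end{enumerate}
Return $\widehat F=F_\tau$, the map $\varphi=\varphi_{\tau-1}\circ\dots\circ\varphi_0$, and the set $R$ of level-$h$ vertices of $F_\tau$.
\end{framed}

At most $N/\beta_j$ vertices ever have level $j$, so the reductions receive valid inputs. In all our applications $\beta_0\ge(\log\log N)^{41}$ and $h\le\tau=O(\log\log N)$, and a reduction at level $j$ outputs at most $N/\sqrt{\beta_j}$ edges. The number of edges ever added is therefore at most
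\begin{equation}\label{eq:added}
2\tau hN/\sqrt{\beta_0}\le N/\beta_0^{1/3}.
\end{equation}

\subsection{Analysis of Algorithm 1 -- Round Complexity}
Give each edge the \emph{weight} $32^{-j}$, where $j$ is the smaller level of its two ends.

\begin{lemma}\label{lem:halve}
Consider a walk in $F_i$ with at least $8$ edges, in which no vertex except possibly the last has level $h$. Then the images of its ends are joined in $F_{i+1}$ by a walk of at most half its weight.
\end{lemma}
\begin{proof}
Cut the walk into segments of $8$ to $15$ edges. Consider one segment, and let $j<h$ be the smallest level on it. Suppose first that all its vertices have level $j$ and that it is shortcut. Then its weight is at least $8\cdot32^{-j}$, and the image of the shortcut has weight at most $4\cdot32^{-j}$.

Otherwise, the segment contains a vertex of level above $j$, or lies inside the domain of the clustering returned for level $j$. In both cases $\varphi_i$ maps all its vertices to levels above $j$. Its weight then drops from at least $32^{-j}$ to at most $15\cdot32^{-j-1}$.
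\end{proof}

\begin{lemma}\label{lem:loop}
If $\tau\ge\log(2D)+5h$, then w.h.p.\ Algorithm~1 returns a $\beta_h$-flattening in $O(\tau)$ rounds.
\end{lemma}
\begin{proof}
Start with a walk from $x$ to $y$ of weight at most $2D$, and follow it through the iterations, always cutting it off at its first vertex of level $h$. While it has at least $8$ edges, apply Lemma~\ref{lem:halve}. Once it has at most $7$ edges, take its image. Each edge of the walk weighs more than $32^{-h}$, while $\tau$ halvings leave a total weight of at most $32^{-h}$. So the final walk has at most $7$ edges. It leads from $\varphi(x)$ to $\varphi(y)$ or to $R$.
\end{proof}

\subsection{A Basic Reduction}

\begin{lemma}\label{lem:basic}
There is a $(\beta\to\beta^{9/8}/4)$-reduction that outputs $O(|U|+N/\beta^{3/4})$ edges and uses $O(|H|+N/\sqrt\beta)$ space.
\end{lemma}
\begin{proof}
Let $n'=N/\beta$ and $b=\lceil\beta^{1/4}\rceil$. Choose a representative in each cluster and join it to the rest of the cluster. Form the quotient of $H[\dom f]$ on the representatives. In the quotient, truncate each adjacency list to $b$ entries. Then run $15$ steps of breadth-first search from every representative, stopping once $b$ vertices are found. This uses $O(n'b^2)$ additional space.

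A representative that finds fewer than $b$ vertices has found its entire ball of radius $15$, and we join it to this ball. This shortcuts every short walk in $\dom f$ that meets its cluster. Each other representative has a set of $b$ representatives. We find a hitting set for these sets, and let $f'$ map each such cluster to an element of the hitting set that lies in its own set.

It remains to find a hitting set of size at most $4n'/\sqrt b$. If $n'<b$, there is nothing to hit. If $b\ge\log^3N$, sampling each element with probability $b^{-1/2}$ works w.h.p. Otherwise $n'\ge N/\log^{12}N$. In this case take the at most $n'/b$ elements that lie in more than $b^2$ sets, sample the others with probability $b^{-1/2}$, and take one element from each set that is still missed. The expected number of choices is at most $3n'/\sqrt b$, and each coin affects this number by at most $b^2+1$. McDiarmid's inequality gives the bound w.h.p.
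\end{proof}

Using this reduction in Algorithm~1, with $\beta_0=\beta$ and $\beta_{j+1}=\beta_j^{1.1}$, gives the following.

\begin{lemma}\label{lem:slow}
Let $\beta\ge(\log\log N)^{41}$ and $\gap(\beta,\Delta)=O(\log\log N)$. W.h.p., a graph $F$ with at most $N/\beta$ vertices can be $\Delta$-flattened in $O(\log D+\gap(\beta,\Delta))$ rounds and $O(|F|+N/\beta^{1/3})$ space.
\end{lemma}

\section{Ancestor Oracles}\label{sec:oracles}

In this section and the next, $G$ is a fixed graph with $|G|\le N$ whose components have diameter at most $D$. All other graphs live on its vertices and have their edges inside its components. For the analysis, fix a rooted spanning forest of $G$ of depth at most $D$. A vertex counts as its own ancestor. Let
\[
Q:=2^{(\log\log N)^2}.
\]
A \emph{$q$-sample} is the graph formed by keeping each edge of $G$ independently with probability $q$. We always have $N^{-1/2}\le q\le1/Q$, and we write
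\[
k:=\lceil q^{-D-1}\rceil,\qquad\kappa:=q^{-2D^2}.
\]
Call a graph \emph{$\beta$-sparse} if it has at most $N/\beta$ vertices and at most $N/\beta$ edges. W.h.p.\ a $q$-sample is $\frac1{4q}$-sparse.

\subsection{Cores}
Let $Z$ be a multiset of at most $N$ vertices, called \emph{terminals}, and let $Z_y$ be the terminals in the subtree of $y$. A child $c$ of $y$ is \emph{light} unless it is one of the $k$ children with the largest $|Z_c|$, with ties broken in a fixed way. Let $\Light(y)$ consist of the terminals at $y$ and those in the subtrees of its light children. Put $w(y)=|\Light(y)|$.

Given a $q$-sample, a terminal of $Z_y$ \emph{reaches} $y$ if its whole tree path to $y$ is sampled. Let $\Live(y)$ be the set of terminals in $\Light(y)$ that reach $y$.

\begin{observation}\label{obs:up}
If $x\in\Light(y)$ and $y'$ is an ancestor of $x$ with $w(y')>w(y)$, then $y'$ is a proper ancestor of $y$.
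\end{observation}
\begin{proof}
Otherwise $y'$ equals $y$ or lies in the subtree of a light child of $y$. In both cases $\Light(y')\subseteq\Light(y)$.
\end{proof}

\begin{lemma}\label{lem:core}
\begin{enumerate}
\item[(a)] Let $\nu$ be a nonnegative weighting of the terminals of one component. These terminals can be partitioned into at most $\kappa$ parts, with distinct vertices as their \emph{cores}, so that the following holds. A part $P$ with core $y$ satisfies $P\subseteq Z_y$ and $\nu(\Light(y))\ge\nu(P)/\kappa$. Moreover, in a $q$-sample independent of $\nu$, w.h.p.\ $\nu(\Live(y))\ge\nu(P)/\kappa$.
\item[(b)] W.h.p., every vertex $y$ is reached by at least $w(y)/\kappa$ terminals.
\end{enumerate}
\end{lemma}
\begin{proof}
The weight of a child means the weight of its subtree. Suppose that $y$ has $k$ disjoint groups of children, each of weight at least $a/(4k)$. In each group, the fraction of the weight that reaches $y$ has mean at least $q^D$, so it is at least $q^D/2$ with probability at least $q^D/2$. Different groups use disjoint tree edges. Hence, except with probability $e^{-kq^D/2}\le e^{-Q/2}$, the weight in these groups that reaches $y$ is at least
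\begin{equation}\label{eq:groups}
aq^D/(8k)\ge a/\kappa.
\end{equation}

(a) Start at the root. At a vertex $y$, recurse into its $2k$ children of largest $\nu$-weight, or into all children if there are fewer. Let the remaining terminals of $Z_y$ form a part with core $y$. This creates at most $2(2k)^D\le\kappa$ parts.

The terminals at $y$ are always in $\Live(y)$. Let $a$ be the total weight of the children that we did not recurse into, and suppose $a>0$. By~\eqref{eq:groups}, it suffices to find $k$ disjoint groups of \emph{light} children, each of weight at least $a/(4k)$. If one of the remaining children weighs at least $a/(4k)$, then so do the $2k$ heaviest children, and at least $k$ of those are light. Otherwise the light remaining children weigh at least $3a/4$ in total. We then greedily form $k$ groups with weights in $[a/(4k),a/(2k))$.

(b) Use unit weights, and let $a>0$ be the total weight of the light children. If one of them weighs at least $a/(4k)$, then so do the $k$ children that are not light. Otherwise, group the light children greedily. Now apply~\eqref{eq:groups} and add the terminals at $y$.
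\end{proof}

\begin{definition}\label{def:oracle}
Let $s\ge\kappa^2$. An \emph{$(s,\Delta)$-oracle of exponent $\gamma$} for $Z$ consists of a set $R$ of at most $N/\Delta$ vertices and, for each $x\in Z$, a list $\Lambda(x)$ of at most $s^\gamma$ vertices. It is built from $q$-samples, and each vertex $y$ is assigned in advance one of these samples, which defines $\Live(y)$. We require that w.h.p.\ there exist a map $\pi:V(G)\to V(G)$ and a set $\Bad\subseteq Z$ with $|\Bad|\le|Z|/s^2$ such that, for every $y$ and every $x\in\Live(y)\setminus\Bad$, the list $\Lambda(x)$ meets
\[
R\cup\{\pi(y'):y'\text{ is an ancestor of }y\}.
\]
\end{definition}

One should think of $\pi(y)$ as a name for $y$. The algorithm knows only $R$ and the lists.

\subsection{Using an Oracle: Pivots}
Consider a family $\mathcal F$ of sets of terminals, each inside one component. It is given by \emph{incidences} $(x,v)$, with $v\in\mathcal F$ and $x\in v$. Incidences carry positive integer weights and may be repeated. Given lists $L(v)$, we say that a vertex $z$ \emph{serves} $(x,v)$ if $z\in L(v)$ or $L(v)\cap R\ne\emptyset$.

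\begin{lemma}\label{lem:pivot}
Suppose that the incidences of each terminal weigh at most $\mu$ in total. Suppose also that we have an $(s,\Delta)$-oracle of exponent $\gamma$ which, given $Z$, is independent of the incidences. In $O(1)$ rounds we can compute a pivot $p(x)$ for each terminal and a list $L(v)$ of size at most $s^{\gamma+20}$ for each set, so that w.h.p.\ the incidences $(x,v)$ not served by $p(x)$ weigh at most $\mu|Z|/s$. We also identify these incidences. The space is $O(1)$ per incidence plus $O((|Z|+|\mathcal F|)s^{\gamma+20})$.
\end{lemma}
\begin{proof}
Let $\eta=s^{-2}$ and $\sigma=\lceil\eta^{-3}\rceil$. To \emph{sample} means to draw $\sigma$ of one's own incidences, independently and in proportion to their weights. W.h.p., a sample hits any fixed collection that has at least an $\eta^2$ fraction of the weight. We ignore terminals without incidences.
\begin{enumerate}
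\item Each $v$ samples, and lets $A(v)$ be the union of $\Lambda(x)$ over the terminals $x$ drawn.
\item Each $x$ samples, and lets $B(x)$ be the union of $\{x\}$ and of $A(v)$ over the sets $v$ drawn.
\item Each $v$ samples again, and lets $L(v)$ be the union of $A(v)$ and of $B(x)$ over the terminals $x$ drawn.
\item Each $x$ samples again, and picks the $p(x)\in B(x)$ that serves the most incidences drawn.
\end{enumerate}
This takes $O(\sigma^3s^\gamma)=O(s^{\gamma+18})$ space per terminal and per set. Afterwards, each incidence is tested with a single lookup.

By Hoeffding's inequality, w.h.p.\ the fraction of the weight of $x$ served by $p(x)$ is within $\eta$ of the best possible in $B(x)$. So it suffices to exhibit good choices $p^*(x)\in B(x)$. We do so after discarding some incidences in three steps. Let $\nu_v$ be the weighting of the terminals given by $v$, and let $|v|$ be its total. Note that $\sum_v|v|\le\mu|Z|$.

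\emph{First step.} Apply Lemma~\ref{lem:core}(a) to each $\nu_v$. Discard a part $P$ with core $y$ if
\[
\nu_v(P)<\eta|v|\qquad\text{or}\qquad\nu_v(\Bad\cap Z_y)>\nu_v(P)/(2\kappa).
\]
A terminal has at most $D+1$ ancestors, and $\sum_v\nu_v(\Bad)\le\eta\mu|Z|$. So we lose weight at most $(\kappa+2\kappa(D+1))\eta\mu|Z|$. For each remaining part,
\[
\nu_v(\Live(y)\setminus\Bad)\ge\eta|v|/(2\kappa)\ge\eta^2|v|.
\]
Hence $A(v)$ meets $R$ or contains $\pi(y')$ for an ancestor $y'$ of $y$. In the first case all incidences of $v$ are served, and we need not consider them further. In the second case, call $y'$ the \emph{target} of the incidences $(x,v)$ with $x\in P$.

Say that a vertex $u$ is \emph{heavy for $v$} if $\nu_v(Z_u)\ge\eta|v|$. At most $(D+1)/\eta$ vertices are heavy for $v$. They include all targets of incidences of $v$, and all ancestors of these targets.

\emph{Second step.} All targets of incidences of $x$ are ancestors of $x$. Let $y^*(x)$ be the highest one that is the target of at least an $\eta$ fraction of the weight of $x$. Then $p^*(x):=\pi(y^*(x))$ lies in $B(x)$ w.h.p. Discard the incidences of $x$ that have a higher target, or all those that have a target if $y^*(x)$ does not exist. We lose at most $(D+1)\eta\mu|Z|$.

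\emph{Third step.} For every remaining incidence $(x,v)$, the vertex $y^*(x)$ is heavy for $v$. Group the remaining incidences of $v$ by $y^*(x)$, and discard the groups of weight below $\eta^2|v|$. We again lose at most $(D+1)\eta\mu|Z|$. The second sample of $v$ hits each other group w.h.p. Thus $p^*(x)\in L(v)$ for all incidences that are left.

The total loss, including that from the empirical choice of $p(x)$, is at most $\kappa^2\eta\mu|Z|\le\mu|Z|/s$.
\end{proof}

\subsection{An Oracle for Small Gaps}\label{sec:small}

\begin{lemma}\label{lem:small}
If $\Delta\le(1/q)^{D^{O(1)}}$, then an $(s,\Delta)$-oracle of exponent $1$ can be built in $O(\log D)$ rounds and $O(|Z|s+q^{1/5}N)$ space.
\end{lemma}
\begin{proof}
We use a single $q$-sample $F$, and we will have $\Bad=\emptyset$. A vertex outside $F$ lists only itself and is its own name. Let $b=\lceil q^{-1/10}\rceil$ and $J=b\lceil\log^2N\rceil$. Choose an integer $g=D^{O(1)}$ with $Jb^{-g}\le(2\Delta)^{-C}$, where $C$ is a large constant. Let $\rho=3Dg$.

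Run Algorithm~1 on $F$ as in Lemma~\ref{lem:slow}, with $\beta_0=1/(4q)$, with $\beta_h\ge2\Delta$, and with $2^\tau32^{-h}>\rho+2D$. We can take $1\le h\le\tau=O(\log D)$. Form a layered graph from disjoint copies of $F_0,\dots,F_\tau$. An edge of $F_i$ has length $2^i$ times its weight, and an arc of length zero leads from each $v$ in layer $i$ to $\varphi_i(v)$ in layer $i+1$. The nodes of layer $\tau$ are \emph{sinks}. Let $\ell(x,z)$ be the distance from $x$ in layer $0$ to a node $z$. Call a path \emph{thin} if it has at most $7$ edges in each layer, and let $\ell'(x,z)$ be the distance along thin paths.

Consider a path of length at most $\rho+2D$ from $x$ to a sink or to a node of level $h$. We claim that it can be made thin without increasing its length, except that its end may change to a node of level $h$. Process the layers in increasing order, always cutting the path off at its first node of level $h$. If it has at least $8$ edges in layer $i<\tau$, use Lemma~\ref{lem:halve} to move this portion into layer $i+1$ at no extra length. The final path has no edge in layer $\tau$, since such an edge is too long. This proves the claim.

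Now repeat the following $J$ times in parallel. Each sink $z$ draws an independent integer $g_z\ge0$ with $\Pr[g_z\ge i]=b^{-i}$, and sets $\theta_z=3Dg_z$. Each terminal $x$ lists a sink that maximizes $\min\{\theta_z,\rho\}-\ell'(x,z)$.

Call a sink \emph{high} if $\theta_z\ge\rho$ in some repetition. Let $R$ consist of the high sinks and all vertices that ever had level $h$. Each terminal also lists one high sink or node of level $h$ that it reaches by a thin path, if there is one. W.h.p.\ there are at most $N/(2\Delta)$ high sinks. This follows from a Chernoff bound if $2\Delta\le\sqrt N$, and otherwise there are none w.h.p. Thus $|R|\le N/\Delta$. The lists have size at most $J+1\le s$. They are computed by $O(\tau)$ Bellman--Ford steps that go backwards through the layers. By~\eqref{eq:added}, these use $O(J\tau q^{1/3}N)=O(q^{1/5}N)$ space.

Fix $y\in V(F)$, and let $Y$ be the set of sinks $z$ with $\ell(y,z)\le\rho+D$. Edges in layer $0$ have length $1$, so every $x\in\Live(y)$ satisfies $|\ell(x,z)-\ell(y,z)|\le D$ for all reachable $z$. If a high sink or a node of level $h$ is within distance $\rho+D$ of $y$, then by the claim every such $x$ lists a vertex of $R$. Otherwise no sink in $Y$ is high, and $\ell'(x,z)=\ell(x,z)$ for every sink with $\ell(x,z)\le\rho$.

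In each repetition, with probability at least $1/b$, the maximum of $\theta_z-\ell(y,z)$ over $Y$ beats all other values by at least $3D$. Indeed, adding $1$ to $g_z$ for a maximizer $z$ maps all outcomes injectively to outcomes with this margin, and it divides their probabilities by $b$. So w.h.p.\ some repetition has this margin. Let $\pi(y)$ be its maximizer.

For $x\in\Live(y)$, the sink $\pi(y)$ is then also the unique maximizer of $\theta_z-\ell(x,z)$ over $Y$. Its value is nonnegative, because $\varphi(x)\in Y$ and $\ell(x,\varphi(x))=0$. Hence $\ell(x,\pi(y))\le\rho$, and this distance is computed exactly. Sinks outside $Y$ have $\min\{\theta_z,\rho\}-\ell'(x,z)<0$. Therefore $x$ lists $\pi(y)$.
\end{proof}

\subsection{An Oracle from Flattenings}

\begin{lemma}\label{lem:chain}
Suppose we are given $D+1$ independent $q$-samples and an independently computed $(D+1)\Delta$-flattening of each. Let $X$ be the total size of these flattenings. Then an $(s,\Delta)$-oracle of exponent $\gamma=360D^2$ can be built in $O(\log D)$ rounds and $O(|Z|s^\gamma+X\log N)$ space.
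\end{lemma}
\begin{proof}
Denote the flattenings by $(\widehat F_a,\varphi_a,R_a)$ for $0\le a\le D$. A vertex outside sample $a$ is regarded as an isolated vertex of $\widehat F_a$ that $\varphi_a$ fixes. Vertices at depth $a$ of the forest are assigned sample $a$. Let $R=\bigcup_aR_a$ and $S=\lceil s^{4D+16}\rceil$.

\emph{Construction.} For each $a$ and each integer $0\le j\le\log|Z|$, make every terminal an \emph{$(a,j)$-source} independently with probability $\min\{1,\kappa^2/2^j\}$. W.h.p.\ there are at most $2\kappa^2|Z|/2^j$ of them. Every vertex $u$ of $\widehat F_a$ within distance $14$ of the image of an $(a,j)$-source chooses one such source $c_{a,j}(u)$. Two sources are neighbors if they are chosen by the two ends of an edge of $\widehat F_a$. Each source keeps arcs to $S$ of its neighbors, or to all of them if there are fewer.

For a terminal $x$, let $\Lambda_a(x)$ contain the sources reachable from $c_{a,j}(\varphi_a(x))$ along at most $7$ kept arcs, for every $j$ for which this source is defined. Also include one vertex of $R_a$ within distance $14$ of $\varphi_a(x)$, if there is one. The union $\Lambda_*(x)=\bigcup_a\Lambda_a(x)$ has size at most $S^8$.

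Let $\Mem(z)=\{x:z\in\Lambda_*(x)\}$. We build a directed graph $\Gamma$ on $Z$. For each source $z\in\Lambda_*(x)$, the terminal $x$ gets arcs to $S^{10}$ independent uniform elements of $\Mem(z)$. By squaring $\lceil\log D\rceil$ times, each $x$ finds the terminals within $2^{\lceil\log D\rceil}<2D$ steps of it in $\Gamma$. Let $\Lambda(x)$ be the union of their lists $\Lambda_*$. Out-degrees in $\Gamma$ are at most $S^{18}$. So both $|\Lambda(x)|$ and the space per terminal are at most $S^{40D}\le s^\gamma$.

\emph{Crowded terminals.} Let $y$ have depth $a$ and $w(y)\ge1$, and put $j=\lfloor\log w(y)\rfloor$. Set $\pi(y)=c_{a,j}(\varphi_a(y))$ if this is defined. All other values of $\pi$ are arbitrary. Call $x\in\Live(y)$ \emph{$a$-crowded} if $\Lambda_a(x)$ misses $R_a\cup\{\pi(y)\}$. We claim that $\Lambda_a(x)$ then contains $S$ distinct $(a,j)$-sources.

By Lemma~\ref{lem:core}(b), w.h.p.\ some $(a,j)$-source $z$ reaches $y$. Since $\varphi_a(x)$ is farther than $14$ from $R_a$, it is within distance $7$ of $\varphi_a(y)$. In turn, $\varphi_a(y)$ is farther than $7$ from $R_a$, so it is within distance $7$ of $\varphi_a(z)$. Thus $c_{a,j}$ is defined along a path of at most $7$ edges from $\varphi_a(x)$ to $\varphi_a(y)$, and it maps this path to a walk that ends at $\pi(y)$. Some arc of this walk was not kept. The tail of the first such arc kept $S$ neighbors, and all of them lie in $\Lambda_a(x)$. This proves the claim.

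For each $j$, the standard probabilistic bound gives a hitting set of size at most $\kappa^3|Z|/(2^jS)$ for these sets of sources. Use it to partition the $a$-crowded terminals into \emph{classes} indexed by pairs $(j,z)$, where $z$ is in the hitting set and the class is contained in $\Mem(z)$. The classes are used only in the analysis. They depend only on the randomness with index $a$.

\emph{Moving up the tree.} Let $\Bad_a$ consist of those $x\in\Live(y)$, for $y$ of depth $a$, such that no terminal within $a$ steps of $x$ in $\Gamma$ has a list $\Lambda_*$ that meets $R\cup\{\pi(y'):y'\text{ is an ancestor of }y\}$. All terminals in $\Bad_a$ are $a$-crowded. We show that w.h.p.
\begin{equation}\label{eq:bad}
|\Bad_a|\le\frac{\kappa^2|Z|}{S^{1/4}}+2\kappa\sum_{a'<a}|\Bad_{a'}|.
\end{equation}

Discard a class $C$ with index $(j,z)$ if $|C|<2^jS^{1/2}$ or $|C|<|\Mem(z)|/S^9$. For each $j$ this loses at most $\kappa^3|Z|/S^{1/2}+|Z|/S$ terminals, since $\sum_z|\Mem(z)|\le S^8|Z|$. Partition each remaining class $C$ by applying Lemma~\ref{lem:core}(a) to its indicator function, and discard the parts with fewer than $|C|/S^{1/4}$ members. This loses at most $\kappa|Z|/S^{1/4}$ terminals. The losses so far sum to at most the first term of~\eqref{eq:bad}.

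Let $P\subseteq C$ be a remaining part with core $y'$. Let $x\in P$, and let $y$ be its ancestor at depth $a$. Then
\[
w(y')\ge|P|/\kappa\ge2^jS^{1/4}/\kappa\ge2^{j+1}>w(y).
\]
By Observation~\ref{obs:up}, $y'$ is an ancestor of $y$ at some depth $a'<a$. Sample $a'$ is independent of $C$, so w.h.p.\ $|\Live(y')\cap C|\ge|P|/\kappa$.

Discard $P$ if $|\Bad_{a'}\cap C\cap Z_{y'}|>|P|/(2\kappa)$. A terminal lies in at most one class and has at most one ancestor at depth $a'$. So this loses at most the second term of~\eqref{eq:bad}.

If $P$ survives, then $(\Live(y')\cap C)\setminus\Bad_{a'}$ makes up at least a $1/(2\kappa S^{9.25})$ fraction of $\Mem(z)$. Given the lists $\Lambda_*$, the set $\Bad_{a'}$ still depends on the arcs of $\Gamma$. To avoid this dependence, split the $S^{10}$ draws for each pair $(x,z)$ into $D+1$ nearly equal batches, numbered $0,\dots,D$. In the definition of $\Bad_a$, allow only arcs from batches $0,\dots,a$. Then batch $a$ is independent of the classes and of all $\Bad_{a'}$ with $a'<a$. So w.h.p.\ every $x\in P$ has an arc of batch $a$ to a terminal of $\Live(y')\setminus\Bad_{a'}$. Since $a'+1\le a$ and $y'$ is an ancestor of $y$, we get $x\notin\Bad_a$. This proves~\eqref{eq:bad}.

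Finally, let $\Bad=\bigcup_a\Bad_a$. By~\eqref{eq:bad} and $s\ge\kappa^2$,
\[
|\Bad|\le(3\kappa)^{D+1}\kappa^2|Z|/S^{1/4}\le|Z|/s^2.\qedhere
\]
\end{proof}

\section{Flattening with Large Gaps}\label{sec:fast}

\subsection{A Reduction for Bounded Degrees}
Let $d\ge Q^{2D^2}$ and $q=d^{-1/(2D^2)}$, so that $\kappa=d$. For an exponent $\gamma\ge1$, put
\[
s_j:=d^{(\gamma+22)^{j+1}}\quad(0\le j\le4),\qquad M=M_\gamma:=s_4^2.
\]
If $M^3>N$, then an $M^3$-clustering has an empty domain and there is nothing to reduce. Otherwise we use the following lemma.

\begin{lemma}\label{lem:bounded}
Let $Z$ contain each vertex of $G$ independently with probability $1/M$. Suppose we have independent $(s_j,4\Delta)$-oracles of exponent $\gamma$ for $Z$, for $j=0,1,2,3$. Then there is an $(M^3\to\Delta)$-reduction for any input $(H,f)$ that is independent of $Z$ and the oracles, and in which $H$ has maximum degree at most $d$. It outputs $O(|U|+N/d)$ edges and uses $O(|H|+N/d)$ space.
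\end{lemma}
\begin{proof}
Call the vertices in clusters of size below $M^2$ \emph{exceptional}. There are at most $N/M$ of them. W.h.p.\ $|Z|\le2N/M$, and terminals make up at least a $1/(2M)$ fraction of every other cluster. Assign to each vertex $u$ of these clusters an \emph{anchor} $\alpha(u)$, a terminal in the same cluster, so that no terminal is used more than $3M$ times.

We apply Lemma~\ref{lem:pivot} four times. Step $j$ uses oracle $j$, with its set $R_j$. It produces pivots $p_j(x)$ and lists $L_j(x)$ of size at most $s_j^{\gamma+21}$ for all anchors $x$.

In step $0$ the sets are indexed by anchors. For each ordered pair $(u,u')$ of equal or adjacent anchored vertices, create an incidence of weight $1$ between the terminal $\alpha(u)$ and the set indexed by $\alpha(u')$. Let $L_0$ be the resulting lists. If the incidence is not served by $p_0(\alpha(u))$, declare $u$ exceptional. Here $\mu=3M(d+1)$, so this creates at most $6N(d+1)/s_0\le6N/d^{20}$ exceptional vertices.

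In step $j\ge1$ the sets are indexed by list entries. For each anchor $x$ and each $z\in L_{j-1}(x)$, create an incidence $(x,z)$ of weight $|\alpha^{-1}(x)|$. Let $L'_j(z)$ be the resulting lists, and put
\[
L_j(x)=\bigcup_{z\in L_{j-1}(x)}L'_j(z).
\]
This has size at most $s_{j-1}^{\gamma+21}s_j^{\gamma+20}\le s_j^{\gamma+21}$. If some incidence of $x$ is not served by $p_j(x)$, declare all of $\alpha^{-1}(x)$ exceptional. Here $\mu=3Ms_{j-1}^{\gamma+21}$, so this creates at most $6N/s_{j-1}\le6N/d^{20}$ exceptional vertices. The four steps use $O(|H|+|Z|s_4)=O(|H|+N/d)$ space.

Call $u$ \emph{raised} if $L_j(\alpha(u))$ meets $R_j$ for some $j$. Consider a walk in $\dom f$ with at most $2^{j+1}$ edges and with no exceptional or raised vertex. We claim that its ends $u',u''$ satisfy $L_j(\alpha(u'))\cap L_j(\alpha(u''))\ne\emptyset$. In fact both lists contain $p_j(\alpha(u))$, where $u$ is a middle vertex of the walk. For $j=0$ this is immediate. For $j\ge1$, induction gives an entry $z\in L_{j-1}(\alpha(u))\cap L_{j-1}(\alpha(u'))$. The list $L'_j(z)$ is contained in $L_j(\alpha(u'))$, so it misses $R_j$. As $(\alpha(u),z)$ is served, this list contains $p_j(\alpha(u))$. The same holds for $u''$.

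We output the following edges.
\begin{itemize}
\item Join each anchored vertex to its anchor. For each $z$, join the anchors $x$ with $z\in L_3(x)$ by a star centered at one of them. By the claim, this shortcuts all short walks in $\dom f$ without exceptional or raised vertices.
\item Join each exceptional vertex to its ball of radius $15$ in $H$. This takes $O(N/d^{20})\cdot d^{17}$ space, and it shortcuts all short walks through exceptional vertices.
\end{itemize}
Finally, each raised vertex knows an element of $\bigcup_jR_j$. Let $f'$ map every vertex within distance $15$ of a raised vertex to the element known by one such vertex. This is a $\Delta$-clustering, and its domain contains all the remaining short walks.
\end{proof}

\subsection{A Reduction for Arbitrary Degrees}

\begin{lemma}\label{lem:wide}
Let $Q^{D^2}\le\beta\le N$ and $\beta'\ge\beta$. There is a preprocessing that computes, in parallel, $(\beta')^2$-flattenings of at most $\log^2N$ graphs that are $\beta^{1/D^3}$-sparse, and then runs for $O(\log D)$ further rounds. Afterwards we can perform one $(\beta\to\beta')$-reduction on any graph $H$ that is independent of the preprocessing and has at most $N/\beta$ vertices and $N/2$ edges.

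The reduction outputs at most $N/\sqrt\beta$ edges. Apart from computing the flattenings, the space is $(|H|+X+N/Q^{1/5})\log^{O(1)}N$, where $X$ is their total size.
\end{lemma}
\begin{proof}
We work in parallel for $d=\beta^2,\beta^4,\beta^8,\dots$, up to the first value that is at least $N$. Let $H_d$ be the subgraph induced by the vertices of degree at most $d$ in $H$. For $d=\beta^2$, let $f_d$ be the identity. For larger $d$, let $f_d$ map each vertex of $H_d$ to a vertex of degree above $\sqrt d$ within distance $15$ in $H$, if there is one. Each $f_d$ is a $\sqrt d$-clustering. Every short walk lies in $H_d$ and inside $\dom f_d$, where $d$ is the smallest value that bounds the degrees on the walk.

Let $\gamma=360D^2$. On $H_d$ we compose the reductions
\[
\sqrt d\ \longrightarrow\ M_1^3\ \longrightarrow\ M_\gamma^3\ \longrightarrow\ \beta'\log N.
\]
The first consists of $O(1)$ applications of Lemma~\ref{lem:basic}, because $M_1=d^{O(1)}$. The second is Lemma~\ref{lem:bounded} with the oracles of Lemma~\ref{lem:small}, which applies because $M_\gamma=(1/q)^{D^{O(1)}}$. The third is Lemma~\ref{lem:bounded} with the oracles of Lemma~\ref{lem:chain}. We combine the $O(\log\log N)$ resulting clusterings into one $\beta'$-clustering, letting each vertex keep any one of its values. The number of new edges is $O(\log\log N)\cdot N/\beta^{3/4}\le N/\sqrt\beta$.

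The terminal sets and the oracles do not depend on $H$, so we build them in the preprocessing, with fresh randomness for each. For each $d$, Lemma~\ref{lem:chain} needs flattenings of $4(D+1)$ samples, with parameter $4(D+1)\beta'\log N\le(\beta')^2$. These samples have rate $q\le\beta^{-1/D^2}$, so they are $\beta^{1/D^3}$-sparse w.h.p.
\end{proof}

\subsection{The Recursion}
Let $t=\lceil\log D\rceil\ge2$.

\begin{lemma}\label{lem:rec}
Let $r=O(\log\log\log N)$ be a nonnegative integer, and suppose that
\[
\beta\ge Q^{D^{3r}}\qquad\text{and}\qquad\gap(\beta,\Delta)\le(8+12t^r)\log D.
\]
W.h.p., a $\beta$-sparse graph can be $\Delta$-flattened in $O((r+1)\log D)$ rounds and $(\log N)^{O(r+1)}N/Q^{1/5}=o(N)$ space, in addition to the space that holds $G$.
\end{lemma}
\begin{proof}
For $r=0$ use Lemma~\ref{lem:slow}. For $r\ge1$, let $W=\gap(\beta,\Delta)$ and run Algorithm~1 with
\[
h=t,\qquad\beta_j=\beta^{2^{jW/t}},\qquad\tau=6t+1.
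\]
By Lemma~\ref{lem:loop}, this gives a $\Delta$-flattening. Levels with $\beta_j>N$ are empty. Every other reduction is performed by Lemma~\ref{lem:wide}, with its own independent preprocessing. Its input has at most $N/2$ edges by~\eqref{eq:added}. The input also depends only on the given graph and on earlier reductions, so it is independent of this preprocessing.

We run all preprocessings in parallel before the loop starts. Together they require at most $\tau h\log^2N\le\log^3N$ flattenings. Since $\tau\le\beta_{j+1}$, at level $j$ it suffices to compute $\beta_{j+1}^4$-flattenings of $\beta_j^{1/D^3}$-sparse graphs. We have $\beta_j^{1/D^3}\ge Q^{D^{3(r-1)}}$ and
\[
\gap\big(\beta_j^{1/D^3},\beta_{j+1}^4\big)=W/t+2+3\log D\le(8+12t^{r-1})\log D.
\]
So the induction hypothesis applies to them. Each depth of the recursion adds $O(\log D)$ rounds and multiplies the space bound by $\log^{O(1)}N$. The total number of calls is $(\log N)^{O(r+1)}=Q^{o(1)}$, so all of them succeed w.h.p.
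\end{proof}

\section{Connectivity with $O(m)$ Total Space}\label{sec:final}

It remains to make the input sparse enough for Lemma~\ref{lem:rec}. We use the following known result.

\begin{lemma}[{\cite[Lemma 4.1 and its proof]{BDELM}}]\label{lem:shrink}
There is a constant $c_0<1$ with the following property. In a graph with $n'$ non-isolated vertices, one can contract edges in $O(1)$ rounds and linear space so that at most $c_0n'$ non-isolated vertices remain, except with probability $e^{-\Omega(n')}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let
\[
r=\lceil\log K/\log t\rceil,\qquad\Delta_0=\big\lceil\max\{N/n,\ Q^{D^{3r+11}}\}\big\rceil.
\]
We show that $O(r\log D)$ rounds suffice. Note that $\log K\le r\log D$.

\emph{Reducing the number of vertices.} Let $\beta_0=\max\{N/n,(\log\log N)^{41}\}$. Apply Lemma~\ref{lem:shrink}, setting isolated vertices aside, until at most $N/\beta_0$ vertices remain. Then compute a $\min\{\Delta_0,2N\}$-flattening by Lemma~\ref{lem:slow}. If $N/n\ge Q$, no shrinking is needed and the gap is $O(r\log D)$. Otherwise $K=\Theta(\log\log N)$, so shrinking takes $O(\log K)$ rounds and the gap is $O(r\log D+\log K)$. In both cases we use $O(r\log D)$ rounds and $O(N)$ space.

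If a component contains no vertex of $R$, then its image in $\widehat F$ has diameter at most $7$, and we identify it in $O(1)$ rounds. In every other component, the image of each vertex is within distance $7$ of $R$. Map each such vertex to a nearby element of $R$, and let $G$ be the quotient of these components of the input under this map. Then $G$ has at most $N/\Delta_0$ vertices, and its components have diameter at most $D$. If $\Delta_0>N$, we are done.

\emph{Reducing the number of edges.} Let
\[
\gamma=360D^2,\qquad s=\Delta_0^{1/D^7},\qquad q=s^{-1/(4D^2)},\qquad\beta=\Delta_0^{1/D^{11}}.
\]
Then $s=\kappa^2$ and $s^{\gamma+20}\le\sqrt{\Delta_0}$, and a $q$-sample is $\beta$-sparse w.h.p. Moreover $\beta\ge Q^{D^{3r}}$. Since $\Delta_0\ge N/n$ and $N\le n^2$,
\[
\gap(\beta,N^2)\le11\log D+K\le(8+12t^r)\log D.
\]
So Lemma~\ref{lem:rec} computes $N^2$-flattenings of $\beta$-sparse graphs in $O(r\log D)$ rounds. These have $R=\emptyset$.

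Let $Z$ contain $\lceil\deg_G(u)/\Delta_0\rceil$ copies of each vertex $u$, so that $|Z|\le3N/\Delta_0$. Flatten $D+1$ samples in parallel, and use Lemma~\ref{lem:chain} to build an oracle for $Z$ with $R=\emptyset$. Orient the edges of $G$ arbitrarily. For each edge $(u,v)$, create an incidence of weight $1$ between a copy of $u$ and a set indexed by $v$, using each copy at most $\Delta_0$ times. Apply Lemma~\ref{lem:pivot}. All of this takes $O(N)$ space.

Let $F$ be the graph on $V(G)$ with the following edges:
\begin{itemize}
\item the edges of $G$ whose incidences are not served;
\item an edge from $u$ to $p(x)$ for each copy $x$ of $u$ that has a pivot;
\item an edge from $v$ to each vertex of $L(v)$.
\end{itemize}
It has $O(N/s)$ edges, so it is $\beta$-sparse. The ends of each edge of $G$ are within distance $2$ in $F$. Hence $F$ has the same components as $G$, and they have diameter at most $2D$.

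\emph{Finding the components.} Compute an $N^2$-flattening of $F$ by Lemma~\ref{lem:rec}. The image of each component has diameter at most $7$, so we can label it with its smallest vertex in $O(1)$ rounds. Composing the maps carries these labels back to the input.

\emph{Unknown diameter.} Try the guesses $D_i=2^{2^i}$ for $i=1,2,\dots$, and abort a run if it is about to exceed its round or space bound. Whatever the guess, vertices with the same label are connected. So a labeling is correct exactly when the two ends of every input edge have the same label, which we check in $O(1)$ rounds.

Let $I$ be the first index with $D_I\ge D$. Then $2^I\le2\log D$ and $I\ge\log\log D$. W.h.p.\ we stop by guess $I$, after
\[
\sum_{i\le I}O\Big(2^i\Big(1+\frac{\log K}{i}\Big)\Big)=O\Big(\log D\cdot\Big\lceil\frac{\log K}{\log\log D}\Big\rceil\Big)
\]
rounds. If a guess exceeds $\log N$, we instead run the algorithm of~\cite{BDELM}, which takes $O(\log D+\log\log n)$ rounds and $O(m)$ space w.h.p.\ without knowing $D$. W.h.p.\ this happens only when $D^2>\log N$, and then that bound is $O(\log D)$.
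\end{proof}

\appendix
\section{\MPC{} Implementation}\label{apx}

\paragraph{Primitives.}
Sorting, prefix sums and predecessor search take $O(1)$ rounds and linear space, and many instances can run side by side~\cite{GSZ,ASSWZ}. We store graphs, maps and lists as collections of tuples, so a list need not fit on one machine. These primitives give duplicate removal, aggregation by key, and batched lookups. They also give weighted sampling from each group of tuples: draw random offsets and locate them among the prefix sums of the weights.

\paragraph{Joins.}
Unions of lists, steps of breadth-first search, and squaring are all joins of two collections on a key. To compute a join, sort by key, count the output tuples of each key, and allocate output positions by prefix sums. Each position then fetches its two input tuples by a lookup. This takes $O(1)$ rounds and space linear in the input and output. The space bounds in the paper count the output before duplicates are removed. Its size is known before it is produced, so a run can be aborted before it overflows.

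\paragraph{Searching within constant distance.}
To find one marked vertex, or a vertex of maximum level, within constant distance of every vertex, we aggregate over neighbors a constant number of times. This uses $O(1)$ words per edge.

\paragraph{Drawing the samples.}
The tree of recursive calls and all its parameters are determined by $n$, $m$ and $D$. So all $q$-samples and random terminal sets can be drawn as soon as $G$ is known. There are $Q^{o(1)}$ of them, each with rate at most $1/Q$. Each machine decides locally which of them contain its edges and vertices, and w.h.p.\ it produces $O(n^\delta)$ tuples. No recursive call needs its own copy of $G$.

\end{document}
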